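\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\amp}{\operatorname{amp}}
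\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The large sieve for characters of fixed order]
{The large sieve for characters of fixed order over $\BF_q[t]$:\\
the full family, ordered by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{The problem}

This paper is about the extent to which Dirichlet characters of a given order are
orthogonal to one another. We start by recalling the question and what is known about it.

\sssec{}

Fix $n\geq 2$. Let $\chi$ run over the primitive Dirichlet characters with $\chi^n=1$
and conductor at most $Q$, and let $f$ run over the squarefree integers up to $M$.
One asks for the least $\Delta$ such that
\begin{equation}\label{e:LS}
\sum_\chi\Bigl|\sum_f a_f\,\chi(f)\Bigr|^2\leq \Delta\sum_f|a_f|^2
\end{equation}
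for all complex numbers $a_f$. There are only $Q^{1+o(1)}$ such characters, so the
classical bound $\Delta\ll M+Q^2$ is wasteful.

\medskip

For $n=2$, Heath-Brown \cite{HB1} proved $\Delta\ll(MQ)^\varepsilon(M+Q)$. For $n\geq3$
the question goes back to Elliott \cite{El}. The orders $3$ and $6$ were studied by Baier
and Young \cite{BY}, who also raise the problem of higher orders, and the order $4$ by Gao
and Zhao \cite{GZ}. In the central case $M=Q$, the bound of \cite{BY} is $Q^{3/2+\varepsilon}$.

\sssec{}

Much more is known about a subfamily. Suppose that the ground field contains the $n$-th
roots of unity, and keep only the residue symbols $(\frac{\cdot}{g})_n$ with $g$ squarefree.
Heath-Brown \cite{HB2} (for $n=3$) and Blomer, Goldmakher and Louvel \cite{BGL} obtained
the bound $M+Q+(MQ)^{2/3}$, up to $(MQ)^\varepsilon$. The version over $\BF_q[t]$ is
\cite[Theorem 1.4]{DFL}.

\medskip

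The bias of Gauss sums shows that the answer is not $M+Q$; see \cite{DR} for $n=3$ under
GRH, and \cite{dFDH} for $n=3,4$ unconditionally. For this subfamily, de Faveri, Dunn and
Hoffstein \cite{dFDH} conjectured the order of magnitude
$$M+Q+M^{1-1/n}Q^{2/n}+M^{2/n}Q^{1-1/n},$$
and the upper bound over number fields has recently been proved by de Faveri \cite{dF}.

\sssec{}\label{sss:barrier}

These upper bounds come from a recursive use of Poisson summation. It relies on reciprocity,
and on ordering the symbols $(\frac{\cdot}{g})_n$ by the size of $g$. In the full family,
a character of conductor $Q$ may need a $g$ of size $Q^{n-1}$. Without roots of unity in the
ground field there is no such $g$ at all.

\medskip

The Riemann hypothesis is of limited help. Applying it to the off-diagonal entries of the
two Gram matrices of \eqref{e:LS} gives
\begin{equation}\label{e:RH}
\Delta\ll(MQ)^\varepsilon\min\{M+QM^{1/2},\ Q+MQ^{1/2}\},
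\end{equation}
which is again $Q^{3/2+\varepsilon}$ at $M=Q$. For the full family and $n\geq3$, we know of
no earlier bound at $M=Q$ with an exponent below $3/2$, over any global field.

\ssec{The results}

We work over $\BF_q[t]$, where $q$ is prime to $n$. We do \emph{not} assume that
$q\equiv1\bmod n$.

\sssec{}

Let $\CX_n(d)$ be the set of primitive Dirichlet characters of $\BF_q[t]$ with $\chi^n=1$
whose conductor has degree $d$. Let $\CP_n(m)$ be the set of monic polynomials
$$f=\prod_P P^{b_P},\qquad \sum_P\deg P=m,\qquad 0<b_P<n,\quad \gcd(b_P,n)=1,$$
where the $P$ are distinct monic primes.

\medskip

Let $\Delta_n(m,d)$ be the least constant in \eqref{e:LS} when $\chi$ runs over
$\bigcup_{d'\leq d}\CX_n(d')$ and $f$ runs over $\bigcup_{m'\leq m}\CP_n(m')$.
Thus all squarefree $f$ of degree $\leq m$ are allowed, and for prime $n$ so are all
$n$-th power free ones.

\medskip

Write $M=q^m$ and $Q=q^d$. For an odd prime $\ell$, set
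$$B_\ell(M,Q)=\max\{M,\ Q,\ M^{1-1/\ell}Q^{2/\ell},\ M^{2/\ell}Q^{1-1/\ell}\},
\qquad c_\ell=\frac{(\ell-1)^2}{4\ell}.$$

Our main result is the following.

\begin{thm}\label{t:main}
Let $n\geq2$ and let $q$ be prime to $n$.

\smallskip

\noindent{\em(a)} We have
$$\Delta_n(m,d)\leq q^{1/3}\,(16n)^{m+d}\,\max\{M,\ Q,\ (MQ)^{2/3}\}.$$

\noindent{\em(b)} If $n$ is a power of an odd prime $\ell$, then
$$\Delta_n(m,d)\leq q^{c_\ell}\,(16n)^{m+d}\,B_\ell(M,Q).$$
\end{thm}

The factor $(16n)^{m+d}$ is at most $(MQ)^\varepsilon$ once $q\geq(16n)^{1/\varepsilon}$.
In this sense part (a) improves on \eqref{e:RH} in the whole range $Q^{1/2}<M<Q^2$. At $M=Q$,
part (b) replaces the exponent $3/2$ by $1+1/\ell$.

\sssec{}

The exponents in Theorem \ref{t:main} cannot be lowered in general:

\begin{thm}\label{t:lower}
Let $\ell$ be an odd prime dividing both $n$ and $q-1$. Then
$$\Delta_n(m,d)\gg_{q,\ell}(1+m+d)^{-2}\,B_\ell(M,Q).$$
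\end{thm}

Together, the two theorems determine the large sieve constant:

\begin{cor}\label{c:exact}
Suppose that $n$ is a power of an odd prime $\ell$, or that $\ell=3$ divides $n$.
Let $q\equiv1\bmod\ell$ be prime to $n$, with $q\geq(16n)^{1/\varepsilon}$. Then, uniformly
in $m$ and $d$,
$$(MQ)^{-\varepsilon}B_\ell(M,Q)\ll_{q,n,\varepsilon}\Delta_n(m,d)
\ll_{q,n}(MQ)^\varepsilon B_\ell(M,Q).$$
\end{cor}

\sssec{}

For prime order we can also drop every restriction on the coefficients. The resulting
inequality is sharp for $M\leq Q$, whether or not $\BF_q$ contains the $\ell$-th roots of unity.

\begin{cor}\label{c:all}
Let $\ell$ be an odd prime not dividing $q$. Define $\Delta^{\mathrm{all}}_\ell(m,d)$ in the
same way as $\Delta_\ell(m,d)$, but with $f$ running over all monic polynomials of degree
$\leq m$. Then
$$\Delta^{\mathrm{all}}_\ell(m,d)\leq 2q^{c_\ell}(16\ell)^{m+d}
\max\{M,\ QM^{1/\ell},\ M^{1-1/\ell}Q^{2/\ell}\}.$$
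For $m\leq d$ the maximum equals $QM^{1/\ell}$, and
$\Delta^{\mathrm{all}}_\ell(m,d)\gg_{q,\ell}QM^{1/\ell}/(1+d)$.
\end{cor}

\sssec{}

Let us spell out the limits of these results. The upper bounds hold for every $q$ prime to
$n$, but they are useful only when $q$ is large compared to $n$. We prove nothing about number
fields. We do not claim that Theorem \ref{t:main} is sharp outside the cases of Corollary
\ref{c:exact}. For instance, the analogy with the bound $M+Q^{5/3}$ of \cite{BY} suggests that
it is not sharp for $n=3$, $q\equiv2\bmod3$ and $Q^{3/2}<M<Q^2$.

\ssec{Where do the exponents come from?}

The proof of Theorem \ref{t:main} is topological and makes no use of Poisson summation.

\sssec{}

The function $(f,\chi)\mapsto\chi(f)$ is the trace function of a rank one local system on a
space of colored configurations. The points of a configuration are the roots $x_i$ of $f$ and
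the roots $y_j$ of the conductor of $\chi$. Character sums over such spaces have been bounded
through the homology of braid groups in \cite{ES} and \cite{Ma}, following \cite{ETW}.

\medskip

The large sieve involves \emph{arbitrary} coefficients $a_f$. Accordingly, we need a vanishing
theorem in which the rank one system is tensored with an \emph{arbitrary} local system in the
variables $x_i$. This is Theorem \ref{t:van}. It says that the integral transform defined by
our kernel moves sheaves by a controlled amount in the perverse t-structure. Such a statement
can be iterated, and so it bounds the trace of every power of the Gram matrix.

\medskip

The vanishing range does not depend on which non-trivial monodromies are attached to the
points $y_j$. This is why we can treat the whole family, for any $q$.

\sssec{}

For general $n$, the vanishing theorem comes from Artin vanishing and the cleanness of Kummer
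sheaves, a combination familiar from work on short character sums such as \cite{SS}. By itself
this argument only recovers \eqref{e:RH}. The gain comes from alternating it with a
cohomological form of the duality principle for the large sieve.

\medskip

When $n$ is a power of $\ell$, we use cleanness first and then reduce modulo $\ell$. (For
reduction modulo $\ell$ as a way to bound twisted Betti numbers, see \cite{PS}.) The rank one
system disappears, and what remains is the pattern of intersections of the divisors
$\{x_i=y_j\}$. This pattern is a \emph{chessboard complex}. In particular, the exponent $2/3$
corresponds to the connectivity bound of \cite{BLVZ}, whose sharpness is due to $3$-torsion
\cite{SW}.

\ssec{Plan of the paper}

In Sect.~\ref{s:van} we state the vanishing theorem and iterate it. In Sect.~\ref{s:arith} we
deduce Theorem \ref{t:main} and Corollary \ref{c:all}. The two parts of the vanishing theorem
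are proved in Sects.~\ref{s:any} and \ref{s:prime}. Sect.~\ref{s:chess} supplies the required
fact about chessboard complexes. Sect.~\ref{s:lower}, which is elementary and independent of
the rest, contains the proof of Theorem \ref{t:lower}.

\ssec{Conventions}

\sssec{}

We write $\Conf_m(\Sigma)$ for the space of \emph{ordered} $m$-tuples of distinct points of
$\Sigma$, and $[m]=\{1,\dots,m\}$. If $\Sigma$ is the complement of a finite set in $\BC$, the
maps that forget points are fiber bundles, and $\Conf_m(\Sigma)$ is connected and aspherical
(Fadell--Neuwirth).

\medskip

We put $O=\BZ[\mu_n]$ and $E=\BQ(\mu_n)\subset\BC$. Local systems have finite rank. An
$E$-local system is \emph{integral} if it comes from a local system of finitely generated
torsion-free $O$-modules. The direct images $f_*$ and $f_!$ are derived.

\sssec{}\label{sss:Artin}

By \emph{Artin vanishing} we mean the following statement \cite[Theorem 10.3.8]{KS}: a
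$\BC$-constructible sheaf on a Stein manifold of dimension $N$ has no cohomology in degrees $>N$.

\section{The vanishing theorem and its iteration}\label{s:van}

In this section we work over $\BC$. We state the topological result on which everything rests,
and derive from it a bound for a space of ``cycles'' of configurations.

\ssec{Statement}

\sssec{}

For $\zeta\in\mu_n$, let $\CK_\zeta$ be the rank one $O$-local system on $\BC^\times$ with
monodromy $\zeta$. By a \emph{twisting system} we mean a local system of the form
$$L=\bigotimes_{i\in[m],\,j\in[d]}\CK_{\zeta_{ij}}(x_i-y_j),\qquad\zeta_{ij}\in\mu_n-\{1\},$$
on the space of pairs $(x,y)\in\Conf_m(\BC)\times\Conf_d(\BC)$ with $x_i\neq y_j$ for all $i,j$.
This notion is stable under duals and under interchanging $x$ and $y$.

\sssec{}

For an odd prime $\ell$, set
$$r_\ell(m,d)=\min\Bigl\{m,\ d,\ \frac{m+(\ell-2)d}{\ell}-c_\ell,\
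\frac{(\ell-2)m+d}{\ell}-c_\ell\Bigr\}.$$
For example, $r_3(m,d)=\min\{m,d,(m+d-1)/3\}$. We have
\begin{equation}\label{e:rB}
q^{m+d-r_\ell(m,d)}\leq q^{c_\ell}B_\ell(M,Q).
\end{equation}
In each of the four affine functions above, the coefficients of $m$ and $d$ are non-negative
with sum at most $1$. Hence, for $s,s'\geq0$,
\begin{equation}\label{e:Lip}
r_\ell(m,d)\leq\max\{s,s'\}+r_\ell(m-s,d-s').
\end{equation}

\begin{thm}\label{t:van}
Let $\Sigma\subset\BC$ be the complement of a finite set, and let $y\in\Conf_d(\Sigma)$. Let
$\CF$ be an $E$-local system on $\Conf_m(\Sigma)$, and let $L$ be a twisting system. Then
\begin{equation}\label{e:H}
H^k(\Conf_m(\Sigma-y),\CF\otimes L)
\end{equation}
vanishes in each of the following cases:

\smallskip

\noindent{\em(a)} $k<r_3(m,d)$;

\smallskip

\noindent{\em(b)} $k<r_\ell(m,d)$, provided that $n$ is a power of the odd prime $\ell$ and
$\CF$ is integral.
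\end{thm}

\sssec{}

Until the end of Sect.~\ref{s:arith} we assume Theorem \ref{t:van} and treat its two cases
together. We write $r$ for $r_3$ in case (a) and for $r_\ell$ in case (b). By Poincar\'e duality,
for integral $\CF$ we have
\begin{equation}\label{e:Hc}
H^e_c(\Conf_m(\Sigma-y),\CF\otimes L)=0\quad\text{for }e>2m-r(m,d).
\end{equation}

\ssec{The amplitude of the integral transform}

In this subsection we restate \eqref{e:Hc} in a form that can be applied repeatedly.

\sssec{}

Stratify $\BC^N$ according to which coordinates are equal. A bounded complex $K$ of $O$-sheaves
on a locally closed union of strata will be called \emph{adapted} if its cohomology sheaves are
locally constant and finitely generated on each stratum. A coordinate projection maps each
stratum onto a stratum by a fiber bundle, so $!$-direct images along such projections preserve
adapted complexes. Set
$$\amp(K)=\max\{b+\dim S\ :\ S\text{ a stratum},\ \CH^b(K)|_S\otimes E\neq0\}.$$

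\sssec{}

Let $W=\Conf_N(\BC)$, $X=\Conf_m(\BC)$ and $Y=\Conf_d(\BC)$. Let $L_!$ be the extension by zero
of a twisting system to $X\times Y$. For an adapted complex $K$ on $W\times X$, put
$$\Psi(K)=(\mathrm{pr}_{W\times Y})_!\bigl(\mathrm{pr}_{W\times X}^*K\otimes
\mathrm{pr}_{X\times Y}^*L_!\bigr),$$
where the projections are those of $W\times X\times Y$.

\begin{prop}\label{p:amp}
We have $\amp(\Psi(K))\leq\amp(K)+m+d-r(m,d)$.
\end{prop}

\begin{proof}
By d\'evissage we can assume that $K$ is a local system on a single stratum $S$, placed in
degree $0$ and extended by zero. Suppose that on $S$ exactly $s$ of the $x_i$ are equal to
coordinates of $w\in W$. Then $\dim S=N+m-s$.

\medskip

Let $(w,y)$ be a point of a stratum $S'\subset W\times Y$ on which exactly $s'$ of the $y_j$
are equal to coordinates of $w$, so that $\dim S'=N+d-s'$. Put $\Sigma=\BC-w$, and let $y'$
consist of the remaining $d-s'$ points $y_j$.

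\medskip

If one of the $s$ fixed points $x_i$ is equal to some $y_j$, the stalk of $\Psi(K)$ at $(w,y)$
is zero. Otherwise, after tensoring with $E$, this stalk is
$$R\Gamma_c(\Conf_{m-s}(\Sigma-y'),\CF\otimes L').$$
Here $L'$ is the product of the factors of $L$ that involve a moving $x_i$ and a point of $y'$.
The local system $\CF$ is the product of $K$ with the remaining factors. It is integral, and it
is defined on all of $\Conf_{m-s}(\Sigma)$.

\medskip

By \eqref{e:Hc}, if this stalk has cohomology in degree $e$, then
$$e+\dim S'-\dim S\leq m+d-s-s'-r(m-s,d-s').$$
By \eqref{e:Lip}, the right-hand side is at most $m+d-r(m,d)$.
\end{proof}

\ssec{Cycles of configurations}

\sssec{}

For $\nu\geq2$, let $C_\nu\subset(X\times Y)^\nu$ be the set of tuples
$(x^1,y^1,\dots,x^\nu,y^\nu)$ in which any two cyclically adjacent configurations are disjoint.
Choose a twisting system for each of the $2\nu$ adjacent pairs, and let $L_\nu$ be their tensor
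product.

\begin{cor}\label{c:cycle}
We have $H^e_c(C_\nu,L_\nu\otimes E)=0$ for $e>2m+2\nu(m+d-r(m,d))$.
\end{cor}

\begin{proof}
Take $W=X$, and start with the constant sheaf on the diagonal of $W\times X$, for which
$\amp=m$. Apply to it the $2\nu$ transforms attached to the chosen twisting systems, going
alternately from $X$ to $Y$ and from $Y$ to $X$. Since $r$ is symmetric, Proposition
\ref{p:amp} shows that the resulting complex $K$ on $W\times X$ satisfies
$$\amp(K)\leq m+2\nu(m+d-r(m,d)).$$

By base change, $R\Gamma_c(C_\nu,L_\nu)=R\Gamma_c(X,K|_{\mathrm{diag}})$. The support of
$\CH^b(K|_{\mathrm{diag}})\otimes E$ has dimension at most $\min\{m,\amp(K)-b\}$. So this sheaf
has no compactly supported cohomology in degrees above $m+\amp(K)-b$.
\end{proof}

\section{From cohomology to the large sieve}\label{s:arith}

In this section we deduce Theorem \ref{t:main} from Corollary \ref{c:cycle}. We will bound the
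matrix
$$T=T_{m,d}=(\chi(f))_{\chi\in\CX_n(d),\,f\in\CP_n(m)}$$
by computing the traces of the powers of $T^*T$.

\ssec{The matrix as a trace function}

\sssec{}

Fix a prime $\lambda\nmid q$ and an isomorphism $\ol\BQ_\lambda\simeq\BC$. Let $A$ be the finite
\'etale $\BF_q$-scheme whose geometric points are the non-trivial homomorphisms
$\alpha:\mu_n(\ol\BF_q)\to\mu_n(\BC)$. Pushing out the Kummer $\mu_n$-torsor on $\BG_m$ along the
tautological homomorphism, we obtain a lisse rank one sheaf $\CK$ on $\BG_m\times A$.

\medskip

For a finite extension $F$ of $\BF_q$, Kummer theory identifies $F^\times/(F^\times)^n$ with the
coinvariants of the Frobenius of $F$ on $\mu_n(\ol\BF_q)$. Hence, as $\alpha$ runs over $A(F)$,
the trace function of $\CK(-,\alpha)$ runs exactly once over the non-trivial characters of
$F^\times$ of order dividing $n$. Passing to an extension of $F$ composes this character with
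the norm.

\sssec{}

Let $U=\{b:0<b<n,\ \gcd(b,n)=1\}$. Consider the $\BF_q$-varieties
$$\mathbf X=(\Conf_m(\BA^1)\times U^m)/S_m,\qquad
\mathbf Y=(\Conf_d(\BA^1)\times A^d)/S_d.$$
We have $\mathbf X(\BF_q)=\CP_n(m)$.

\medskip

A point of $\mathbf Y(\BF_q)$ is a squarefree monic polynomial of degree $d$, together with a
non-trivial character of order dividing $n$ of the multiplicative group of each of its residue
fields. Since $n$ is prime to $q$, every character in $\CX_n(d)$ has a squarefree conductor.
Therefore $\mathbf Y(\BF_q)=\CX_n(d)$.

\medskip

The sheaf $\bigotimes_{i,j}\CK(y_j-x_i,\alpha_j)^{\otimes b_i}$ is equivariant for the free
action of $S_m\times S_d$. So it descends to a lisse rank one sheaf $\CL$ on the open subset of
$\mathbf X\times\mathbf Y$ where the two configurations are disjoint. Grouping the pairs
$(x_i,y_j)$ into Frobenius orbits, we see that the trace function of $\CL$ is
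$(f,\chi)\mapsto\chi(f)$. Outside this open subset, $\chi(f)=0$.

\sssec{}

Let $\mathbf C_\nu\subset(\mathbf X\times\mathbf Y)^\nu$ be the open subset where cyclically
adjacent configurations are disjoint. Let $\CL_\nu$ be the tensor product of the pullbacks of
$\CL$ and $\CL^{-1}$, taken alternately along the $2\nu$ adjacent pairs. With indices modulo
$\nu$, we have
$$\Tr\bigl((T^*T)^\nu\bigr)=\sum_{f_1,\chi_1,\dots,f_\nu,\chi_\nu}\ \prod_a\chi_a(f_a)\,
\ol{\chi_a(f_{a+1})}.$$
This is the sum of the trace function of $\CL_\nu$ over $\mathbf C_\nu(\BF_q)$.

\medskip

The sheaf $\CL_\nu$ has finite order. By Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De}, the
eigenvalues of Frobenius on its $H^e_c$ have absolute value at most $q^{e/2}$. The
Grothendieck trace formula now gives
\begin{equation}\label{e:trace}
\|T\|^{2\nu}\leq\Tr\bigl((T^*T)^\nu\bigr)\leq
\sum_e q^{e/2}\dim H^e_c(\mathbf C_{\nu,\ol\BF_q},\CL_\nu).
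\end{equation}

\ssec{The Betti numbers}

In this subsection we bound the right-hand side of \eqref{e:trace}.

\sssec{}

The dimensions in \eqref{e:trace} can be computed over $\BC$. Indeed, our constructions make
sense over the strict henselization $R$ of $\BZ$ at the characteristic of $\BF_q$. We use the
following fact \cite[Th\'eor\`eme 4.7.1]{Ka}: for a lisse sheaf on the complement of a relative
normal crossings divisor in a smooth proper $R$-scheme, the direct images with compact support
to $\operatorname{Spec}R$ are lisse.

\medskip

The space $C_\nu$ is stratified by spaces $\Conf_N(\BA^1)$. Each of them has such a
compactification, since $\Conf_N(\BA^1)\simeq\BA^1\times\BG_m\times M_{0,N+1}$ for $N\geq2$; see
\cite{Kn}. Over $R$, the scheme $\mathbf C_\nu$ is the quotient by
$\Gamma=(S_m\times S_d)^\nu$ of a disjoint union of copies of $C_\nu$, one for each labeling of
the points by elements of $U$ and $A$. Taking $\Gamma$-invariants, we obtain the claim.

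\sssec{}

Over $\BC$, the pullback of $\CL_\nu$ to each copy of $C_\nu$ is of the form
$L_\nu\otimes\BC$. Indeed, its monodromies are the values of the characters
$\alpha_j^{\pm b_i}$ on a generator of $\mu_n$, and they are non-trivial because $b_i$ is prime
to $n$. By Corollary \ref{c:cycle}, only the degrees
\begin{equation}\label{e:top}
e\leq2m+2\nu(m+d-r(m,d))
\end{equation}
contribute to \eqref{e:trace}.

\medskip

We also need a bound on the Betti numbers that is exponential in $\nu$. We use the cells of
Bj\"orner and Ziegler \cite{BZ}.

\begin{lem}\label{l:Betti}
We have $\sum_e\dim H^e_c(\mathbf C_\nu(\BC),\CL_\nu)\leq(16(n-1))^{\nu(m+d)}$.
\end{lem}

\begin{proof}
Order $\BC$ lexicographically, first by the real part and then by the imaginary part. For each
pair of points that lie in the same configuration or in adjacent ones, record which of the two
is smaller and whether their real parts agree.

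\medskip

The points of $C_\nu$ with a given record form a convex open subset of a real linear subspace,
i.e., a cell. A point of $C_\nu$ on the boundary of this cell satisfies all the equalities of
real parts that define the subspace, and at least one more. So it lies in a cell of smaller
dimension. The group $\Gamma$ permutes the labeled cells freely. Hence the sum in the lemma is
at most the number of $\Gamma$-orbits of labeled cells.

\medskip

Each orbit has a representative in which all $2\nu$ configurations are listed in increasing
order. This representative is determined by the labeling and by two pieces of data for each
adjacent pair: the shuffle that merges the two lists, and the set of consecutive points of the
merged list with equal real parts. There are at most $(n-1)^{\nu(m+d)}$ labelings, and at most
$4^{m+d}$ choices for each of the $2\nu$ pairs.
\end{proof}

\ssec{End of the proofs}

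\sssec{Proof of Theorem \ref{t:main}}

Insert \eqref{e:top} and Lemma \ref{l:Betti} into \eqref{e:trace}, take the $\nu$-th root, and
let $\nu\to\infty$. We obtain
$$\|T_{m,d}\|^2\leq(16(n-1))^{m+d}\,q^{m+d-r(m,d)}.$$

The constant $\Delta_n(m,d)$ is the squared norm of a matrix with blocks $T_{m',d'}$, where
$m'\leq m$ and $d'\leq d$. So it is at most $\sum\|T_{m',d'}\|^2$. By \eqref{e:Lip}, the function
$m+d-r(m,d)$ is non-decreasing in both variables. Since $\sum_{a\leq m}C^a\leq(C+1)^m$, we get
$$\Delta_n(m,d)\leq(16n)^{m+d}\,q^{m+d-r(m,d)}.$$
It remains to apply \eqref{e:rB}. \qed

\sssec{Proof of Corollary \ref{c:all}}

Every monic $f$ can be written uniquely as $f_0u^\ell$, where $f_0$ is free of $\ell$-th powers.
We have $\chi(f)=\chi(f_0)|\chi(u)|$. Splitting the columns of the matrix according to $u$, we get
$$\Delta^{\mathrm{all}}_\ell(m,d)\leq\sum_{0\leq v\leq m/\ell}q^v\,\Delta_\ell(m-\ell v,d).$$
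For these $v$ we have $q^vB_\ell(Mq^{-\ell v},Q)\leq\max\{B_\ell(M,Q),QM^{1/\ell}\}$. The term
$M^{2/\ell}Q^{1-1/\ell}$ is at most $QM^{1/\ell}$ if $M\leq Q$, and at most
$M^{1-1/\ell}Q^{2/\ell}$ if $M\geq Q$. So the upper bound follows from Theorem \ref{t:main}(b).

\medskip

For the lower bound we can assume that $d$ is large. Choose $d'\in(d-\ell,d]$ divisible by
$\ell-1$. Each prime of degree $d'$ is the conductor of a character of order $\ell$, and there
are $\gg Q/d$ such primes. If $m\leq d$, these characters take the value $1$ on every $u^\ell$
of degree $\leq m$. Now let $a_f$ be the indicator function of the $\ell$-th powers. \qed

\section{Vanishing for an arbitrary order}\label{s:any}

In this section we prove Theorem \ref{t:van}(a). Let $\rho(m,d)$ be the infimum of the degrees
$k$ in which \eqref{e:H} is non-zero, taken over all choices of $(\Sigma,y,\CF,L)$. We have to
show that $\rho\geq r_3$.

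\ssec{Two properties of the function $\rho$}

\sssec{}

The first property is the counterpart of the fact that a matrix and its adjoint have the same
norm.

\begin{lem}\label{l:sym}
We have $\rho(m,d)=\rho(d,m)$.
\end{lem}

\begin{proof}
Suppose that \eqref{e:H} is non-zero for $k=\rho(m,d)$. Consider the fiber bundles
$$\Conf_m(\Sigma)\overset{p_1}\longleftarrow\Conf_{m+d}(\Sigma)
\overset{p_2}\longrightarrow\Conf_d(\Sigma).$$
The local system $\CG=\CH^k(p_{2*}(p_1^*\CF\otimes L))$ is non-zero, and the lower cohomology
sheaves vanish. By the Leray spectral sequence of $p_2$,
$$H^k(\Conf_{m+d}(\Sigma),p_1^*\CF\otimes L\otimes p_2^*\CG^\vee)=
H^0(\Conf_d(\Sigma),\CG\otimes\CG^\vee)\neq0.$$
By the Leray spectral sequence of $p_1$, the local system $\CG^\vee\otimes L$ on a fiber
$\Conf_d(\Sigma-x)$ must then have cohomology in some degree $\leq k$. So
$\rho(d,m)\leq\rho(m,d)$, and the reverse inequality follows by symmetry.
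\end{proof}

\sssec{}

The second property allows us to remove one point $y_j$ at the price of at least two points
$x_i$. It will be proved in Sect.~\ref{ss:rec}.

\begin{prop}\label{p:rec}
For $d\geq1$ we have
$$\rho(m,d)\geq\min\Bigl\{m,\ \min_{2\leq t\leq m}\bigl(t-1+\rho(m-t,d-1)\bigr)\Bigr\}.$$
\end{prop}

\sssec{Proof of Theorem \ref{t:van}(a)}

We use induction on $m+d$. By Lemma \ref{l:sym} we can assume that $m\geq d$. For $d=0$ there is
nothing to prove. For $d\geq1$, by Proposition \ref{p:rec} it suffices to check that
$$t-1+r_3(m-t,d-1)=\min\Bigl\{m-1,\ d+t-2,\ \frac{m+d+2t-5}{3}\Bigr\}$$
is at least $r_3(m,d)$ whenever $2\leq t\leq m$.

\medskip

The second entry is $\geq d$, and the third is $\geq(m+d-1)/3$. The first entry is $\geq d$ if
$m>d$. If $m=d$, it is $\geq(2m-1)/3$, because $m\geq2$. \qed

\ssec{Proof of Proposition \ref{p:rec}}\label{ss:rec}

We compare cohomology with and without supports along the divisor where some $x_i$ equals $y_1$.

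\sssec{Step 1}

Put $Z=\Conf_m(\Sigma-y)$. By Poincar\'e duality, it suffices to prove the following: if
$H^e_c(Z,\CF\otimes L)\neq0$ and $e>m$, then
\begin{equation}\label{e:goal}
2m-e\geq t-1+\rho(m-t,d-1)\quad\text{for some }2\leq t\leq m.
\end{equation}

Let $V=(\BP^1-y_1)^m$. Let $\jmath:V\to(\BP^1)^m$ be the inclusion, and let $D$ be the complement
of $V$. Let $\CN$ be the extension of $\CF\otimes L$ by zero from $Z$ to $V$. There is an exact
sequence
$$H^{e-1}(D,\jmath_*\CN|_D)\to H^e_c(Z,\CF\otimes L)\to H^e(V,\CN).$$
Since $V\simeq\BC^m$, the last term is zero by Artin vanishing. So the first term is non-zero.

\sssec{Step 2}

For a non-empty subset $I\subset[m]$ of size $t$, let $D_I\subset D$ be the locus where
$x_i=y_1$ exactly for $i\in I$. It contains the open subset $Z_I\simeq\Conf_{m-t}(\Sigma-y)$.
We compute the stalk of $\jmath_*\CN$ at a point $x\in D_I$.

\medskip

A small neighborhood of $x$ has the form $\mathbb D^I\times\mathbb B$. Here $\mathbb D$ is a disc
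around $y_1$, and $\mathbb B$ is a polydisc around $x'=(x_i)_{i\notin I}$. The sheaf $\CN$ is
locally constant along the orbits of the radial contraction of $\mathbb B$ to $x'$. So the stalk
equals
$$R\Gamma\bigl((\mathbb D-y_1)^I\times\{x'\},\CN\bigr).$$

From this formula we read off three facts.

\begin{itemize}
\item The stalk is zero if $x\notin Z_I$, because then $\CN$ vanishes on this slice.

\item It is concentrated in degrees $\leq t$, by Artin vanishing.

\item It is zero if $t=1$. Indeed, $\CF$ extends across $\{x_i=y_1\}$, so the monodromy of $\CN$
on the punctured disc is the scalar $\zeta_{i1}\neq1$.
\end{itemize}

\sssec{Step 3}

Write $L=L_1\otimes L'$, where $L_1$ is the product of the factors with $j=1$. Run Step 2 with
the single point $y_1$ in place of $y$, and with $L_1$ in place of $L$. The degree $a$ cohomology
sheaf then restricts to a local system $\CF_{I,a}$ on $\Conf_{m-t}(\Sigma-y_1)$.

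\medskip

The local system $L'$ is defined on a neighborhood of $Z_I$ in $(\BP^1)^m$. Therefore
$$\CH^a(\jmath_*\CN)|_{Z_I}\simeq\CF_{I,a}\otimes L'|_{Z_I}.$$
The factors of $L'$ with $i\in I$ are constant on $Z_I$. So $L'|_{Z_I}$ is a twisting system for
the $m-t$ moving points and the points $y_2,\dots,y_d$ of $\Sigma-y_1$. By the definition of
$\rho$ and Poincar\'e duality,
$$H^b_c(Z_I,\CH^a(\jmath_*\CN))=0\quad\text{for }b>2(m-t)-\rho(m-t,d-1).$$

By Steps 1 and 2, one of the groups $H^b_c(Z_I,\CH^a(\jmath_*\CN))$ with $a+b=e-1$, $a\leq t$
and $t\geq2$ is non-zero. This gives \eqref{e:goal}. \qed

\section{Vanishing for prime power order}\label{s:prime}

In this section $n$ is a power of an odd prime $\ell$. We reduce Theorem \ref{t:van}(b) to a
statement about a finite simplicial complex.

\ssec{Chessboard complexes}

\sssec{}

A \emph{matching} is a subset $\sigma\subset[m]\times[d]$ that projects injectively to both
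factors. Let $\Ch_\bullet(m,d)$ be the augmented chain complex over $\BF_\ell$ of the simplicial
complex of matchings. We grade it so that $\sigma$ has degree $|\sigma|$; in particular, the
empty matching has degree $0$.

\begin{prop}\label{p:chess}
We have $H_k(\Ch_\bullet(m,d))=0$ for $k<r_\ell(m,d)$.
\end{prop}

For $\ell=3$ this follows from \cite[Theorem 1.1]{BLVZ}. The proposition is only a tool for us,
and we claim no priority for it. We prove it for all odd $\ell$ in Sect.~\ref{s:chess}.

\ssec{Proof of Theorem \ref{t:van}(b)}

\sssec{Step 1: reduction modulo $\ell$}

Put $X=\Conf_m(\Sigma)$, and let $D_{ij}\subset X$ be the divisor $\{x_i=y_j\}$. For
$\sigma\subset[m]\times[d]$, the intersection $D_\sigma=\bigcap_{(i,j)\in\sigma}D_{ij}$ is
non-empty exactly when $\sigma$ is a matching. In particular, the union of the $D_{ij}$ has
normal crossings.

\medskip

Let $\jmath:\Conf_m(\Sigma-y)\to X$ be the inclusion of the complement of this union. The
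monodromy of $\CF\otimes L$ around $D_{ij}$ is the scalar $\zeta_{ij}\neq1$. Hence
$\jmath_!(\CF\otimes L)\simeq\jmath_*(\CF\otimes L)$. Choosing an $O$-lattice $\CF_O$ in $\CF$,
we find that \eqref{e:H} equals $\mathsf H^k\otimes E$, where
$$\mathsf H^k=H^k(X,\jmath_!(\CF_O\otimes L))$$
is a finitely generated $O$-module.

\medskip

Let $\varpi=1-\zeta$, where $\zeta$ is a primitive $n$-th root of unity. Then
$O/\varpi=\BF_\ell$, and $L/\varpi$ is the constant sheaf. So $\mathsf H^k/\varpi$ embeds into
\begin{equation}\label{e:modl}
H^k(X,\jmath_!\jmath^*\ol\CF),\qquad\ol\CF=\CF_O/\varpi.
\end{equation}
If \eqref{e:modl} vanishes, then $\mathsf H^k$ is torsion. Thus it suffices to show that
\eqref{e:modl} vanishes for $k<r_\ell(m,d)$.

\sssec{Step 2: the universal cover}

Let $\wt X$ be the universal cover of $X$, and let $\wt D_\sigma$ be the preimage of $D_\sigma$.
Let $\Pi_\sigma$ be the set of connected components of $\wt D_\sigma$.

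\medskip

Let $I(\sigma)\subset[m]$ be the set of rows of a matching $\sigma$. Then $D_\sigma$ is a fiber
of the bundle $X\to\Conf_{I(\sigma)}(\Sigma)$. The fiber and the base are connected and
aspherical. Hence $\pi_1(D_\sigma)$ injects into $\pi_1(X)$, and every component of
$\wt D_\sigma$ is contractible.

\medskip

Put $V_\sigma=\BF_\ell[\Pi_\sigma]$. For $\tau\subset\sigma$, the inclusion
$\wt D_\sigma\subset\wt D_\tau$ gives a map $V_\sigma\to V_\tau$. Using the simplicial signs, we
obtain a chain complex
$$\mathsf C_k=\bigoplus_{|\sigma|=k}V_\sigma.$$

The sheaf $\jmath_!\jmath^*\ol\CF$ has the Mayer--Vietoris resolution with terms
$\bigoplus_{|\sigma|=k}\ol\CF|_{D_\sigma}$. On $\wt X$ the sheaf $\ol\CF$ becomes constant, say
with fiber $F$. So the cohomology of the pullback of $\jmath_!\jmath^*\ol\CF$ to $\wt X$ is
$\operatorname{Hom}(H_\bullet(\mathsf C),F)$. By the Cartan--Leray spectral sequence, it remains
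to prove that
\begin{equation}\label{e:C}
H_k(\mathsf C)=0\quad\text{for }k<r_\ell(m,d).
\end{equation}

\sssec{Step 3: adding strands}

We claim that for $\tau\subset\sigma$ the map $V_\sigma\to V_\tau$ has a section $e_\tau$ with
the following property: for every $\tau'\subset\sigma$, the composition
$V_\tau\to V_\sigma\to V_{\tau'}$ factors through $V_\tau\to V_{\tau\cap\tau'}$.

\medskip

Choose a point of $\wt D_\sigma$. It identifies the sets $\Pi_{\tau'}$, for all
$\tau'\subset\sigma$, with the pure braid groups
$$\pi_1(X)/\pi_1(D_{\tau'})=\pi_1(\Conf_{I(\tau')}(\Sigma)).$$
The maps between these sets become the homomorphisms that forget strands.

\medskip

Up to isomorphism, this diagram of groups does not depend on the base point in
$\Conf_{I(\sigma)}(\Sigma)$. So we can assume that the points indexed by $I(\tau)$ lie in a disc
containing $\BC-\Sigma$, and that the other points lie outside this disc. Braids on $I(\tau)$ are
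the same as braids in the disc. Let $e_\tau$ add the other points as constant strands. This map
has the required property.

\sssec{Step 4: a filtration}

Define
$$F^sV_\sigma=\bigcap_{\tau\subset\sigma,\ |\tau|<s}\ker(V_\sigma\to V_\tau),
\qquad N_\tau=F^{|\tau|}V_\tau.$$
This is a finite filtration of $\mathsf C$ by subcomplexes. The natural map
$$F^sV_\sigma/F^{s+1}V_\sigma\to\bigoplus_{\tau\subset\sigma,\ |\tau|=s}N_\tau$$
is injective by definition. It is also surjective: by Step 3, for $v\in N_\tau$ the element
$e_\tau(v)$ maps to zero in $V_{\tau'}$ whenever $\tau'$ does not contain $\tau$.

\medskip

Under these isomorphisms, the face maps become the obvious projections. The matchings containing
a given matching $\tau$ of size $s$ correspond to the matchings of an $(m-s)\times(d-s)$ board.
Hence
$$\operatorname{gr}^s\mathsf C_\bullet\simeq
\bigoplus_{|\tau|=s}N_\tau\otimes\Ch_{\bullet-s}(m-s,d-s).$$
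By Proposition \ref{p:chess}, this complex is exact in degrees $<s+r_\ell(m-s,d-s)$. In view of
\eqref{e:Lip}, we obtain \eqref{e:C}. \qed

\section{Chessboard complexes in characteristic $\ell$}\label{s:chess}

In this section we prove Proposition \ref{p:chess}. We find the chessboard complex inside the
global sections of a complex of vector bundles on $\BP^m$, and show that the latter is exact
outside a subset of large codimension. The idea of controlling cohomology by the codimension of
a critical set is borrowed from the theory of arrangements \cite{CDFV}.

\medskip

We work over $\kappa=\ol\BF_\ell$. By symmetry, we can assume that $m\geq d\geq1$.

\ssec{A complex of vector bundles}

\sssec{}

Let $\pi:(\BP^1)^m\to\BP^m$ be the quotient by $S_m$. It is finite and flat, and we regard the
points of $\BP^m$ as effective divisors of degree $m$ on $\BP^1$.

\medskip

Fix $y\in\Conf_d(\BA^1)$. For $S\subset[m]$, let $\CO_S$ be the line bundle on $(\BP^1)^m$
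defined by the following conditions on a rational function:

\begin{itemize}
\item it has at most simple poles along $\{x_i=y_j\}$ for $i\in S$ and $j\in[d]$, and no other
poles;
\item it vanishes along $\{x_i=\infty\}$ for $i\in S$.
\end{itemize}

Let $dx_S$ be the wedge product of the $dx_i$, $i\in S$, and put
$$\CE^k=\bigoplus_{|S|=k}\pi_*\CO_S\cdot dx_S.$$

\sssec{}

Let $s_{ii'}$ act on rational functions by interchanging $x_i$ and $x_{i'}$. Set
$$\xi_i=\sum_{i'\neq i}\frac{1}{x_i-x_{i'}}(1-s_{ii'}),\qquad
\gamma(t)=\sum_{j=1}^d\frac1{t-y_j}.$$

The operators $\xi_i$ commute with one another. This identity over $\BZ$ is the coefficient of
$c^2$ in the commutativity of the Dunkl operators $\partial_i+c\,\xi_i$, see \cite{Du}.
For $i\neq i'$, the commutator
$$[\xi_i,\gamma(x_{i'})]=\frac{\gamma(x_{i'})-\gamma(x_i)}{x_i-x_{i'}}\,s_{ii'}$$
is symmetric in $i$ and $i'$. Hence the operators $\gamma(x_i)-\xi_i$ commute as well. So the
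formula
$$\nabla(\varphi\,dx_S)=\sum_{i\notin S}(\gamma(x_i)-\xi_i)(\varphi)\,dx_i\wedge dx_S$$
defines an operator with $\nabla^2=0$. It is linear over symmetric functions. We write
$\nabla=\nabla_\gamma-\nabla_\xi$ for its two parts.

\medskip

Both parts map $\CE^k$ to $\CE^{k+1}$. For $\nabla_\gamma$ this is clear. For $\nabla_\xi$, note
that a divided difference creates no pole along the diagonal, and that $(x_i-x_{i'})^{-1}$
vanishes along $\{x_i=\infty\}$ and $\{x_{i'}=\infty\}$. Thus $(\CE^\bullet,\nabla)$ is a complex
of vector bundles on $\BP^m$, which depends algebraically on $y$.

\begin{lem}\label{l:summand}
The dual of $H_k(\Ch_\bullet(m,d))\otimes\kappa$ is a direct summand of
$H^k(\BP^m,\CE^\bullet)$.
\end{lem}

\begin{proof}
The line bundle $\CO_S$ is an external product of copies of $\CO(d-1)$ and $\CO$, so it has no
higher cohomology. Its global sections have the basis
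$$e_\phi=\prod_{i\in S}\frac1{x_i-y_{\phi(i)}},\qquad\phi:S\to[d].$$
For $i\notin S$, the identity
$$\frac1{x_i-x_{i'}}\Bigl(\frac1{x_{i'}-y_j}-\frac1{x_i-y_j}\Bigr)=
\frac1{(x_i-y_j)(x_{i'}-y_j)}$$
gives
$$(\gamma(x_i)-\xi_i)(e_\phi)=\sum_j\bigl(1-|\phi^{-1}(j)|\bigr)\,e_{\phi\cup\{i\mapsto j\}}.$$

It follows that the injective maps $\phi$ span a subcomplex, and that this subcomplex is the dual
of $\Ch_\bullet(m,d)\otimes\kappa$. The non-injective maps span a complementary subcomplex.
\end{proof}

\sssec{}

Let $\mathsf Z\subset\BP^m\times\Conf_d(\BA^1)$ be the closed set of pairs $(f,y)$ for which the
fiber of $\CE^\bullet$ at $f$ is not exact. In the rest of this section we will prove that
\begin{equation}\label{e:dimZ}
\dim\mathsf Z\leq m+d-r_\ell(m,d).
\end{equation}

Let us show that this implies Proposition \ref{p:chess}. For a general $y$, the fiber
$\mathsf Z_y\subset\BP^m$ has codimension $\geq r_\ell(m,d)$. The complex $\CE^\bullet$ is exact
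outside $\mathsf Z_y$, so it is isomorphic to its local cohomology along $\mathsf Z_y$. The local
cohomology of a vector bundle on a smooth variety vanishes in degrees below the codimension.
Hence $H^k(\BP^m,\CE^\bullet)=0$ for $k<r_\ell(m,d)$, and Lemma \ref{l:summand} applies.

\ssec{Equations for $\mathsf Z$}

In this subsection we show that a root of $f$ whose multiplicity is prime to $\ell$ imposes a
condition on $y$. We then estimate how many of these conditions are independent.

\begin{lem}\label{l:eq}
Let $(f,y)\in\mathsf Z$. Let $z\in\BA^1-y$ be a point of $f$ whose multiplicity $e$ is prime to
$\ell$. Then $\gamma(z)$ belongs to a finite subset of $\kappa$ that depends only on $f$, on $z$,
and on those $y_j$ that lie in the support of $f$.
\end{lem}

\begin{proof}
We work over the completed local ring $\widehat\CO$ of $\BP^m$ at $f$. The algebra
$\pi_*\CO\otimes\widehat\CO$ is a product of local rings, indexed by the points of
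$\pi^{-1}(f)$. Let $\epsilon_i$ be the idempotent corresponding to the points with $x_i=z$.

\medskip

Near these points $\CO_S=\CO_{S-\{i\}}$. So the operator $h=\sum_i\epsilon_i\iota_i$, where
$\iota_i$ is contraction with $\partial/\partial x_i$, acts on $\CE^\bullet\otimes\widehat\CO$.
We have
$$\nabla_\gamma h+h\nabla_\gamma=\sum_i\epsilon_i\gamma(x_i).$$
The right-hand side is $S_m$-invariant, so it lies in $\widehat\CO$. Its value at $f$ is
$e\gamma(z)$. Thus, on the fiber at $f$,
$$\nabla h+h\nabla=e\gamma(z)-\Theta,\qquad\Theta=\nabla_\xi h+h\nabla_\xi.$$

The fiber is not exact, so this null-homotopic operator is not invertible. In other words,
$e\gamma(z)$ is an eigenvalue of $\Theta$. Finally, if $y_j$ is not in the support of $f$, the
divisors $\{x_i=y_j\}$ do not meet $\pi^{-1}(f)$. So neither the fiber nor $\Theta$ depends on
such a $y_j$.
\end{proof}

\sssec{}

The derivative of $\gamma(z)$ with respect to $y_j$ is $(z-y_j)^{-2}$. We bound the rank of the
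resulting Jacobian matrix by a Wronskian argument.

\begin{lem}\label{l:rank}
Let $z_1,\dots,z_u,y_1,\dots,y_{d'}$ be distinct elements of $\kappa$, and let $k$ be the rank of
the matrix $((z_i-y_j)^{-2})$. Then either $k=d'$, or
$$\ell k\geq au+bd'-ab$$
for some integers $a\geq1$ and $b\geq0$ with $a+b=\ell-1$.
\end{lem}

\begin{proof}
Put $P=\prod_i(t-z_i)$, and consider the linear map
$$\Lambda:\kappa[t]\to\kappa^{d'},\qquad h\mapsto\bigl((h/P)'(y_j)\bigr)_j.$$
It is surjective by Hermite interpolation, and its kernel is a module over $\kappa[t^\ell]$.

\medskip

For $\deg h\leq u$, the functions $h/P$ fill the span of $1$ and the $(t-z_i)^{-1}$. So $\Lambda$
has rank $k$ on polynomials of degree $\leq u$. Hence the set $J\subset\{0,\dots,u\}$ of degrees
$\leq u$ of non-zero elements of $\ker\Lambda$ has $u+1-k$ elements. Let $s\geq1$ be the number of
residue classes modulo $\ell$ that meet $J$.

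\medskip

Suppose that $s=\ell$. Then every integer $>u$ is the degree of an element of $\ker\Lambda$. So
$\Lambda$ is already surjective on polynomials of degree $\leq u$, and $k=d'$.

\medskip

Suppose now that $s<\ell$. Let $\delta_1,\dots,\delta_s$ be the smallest elements of $J$ in its
$s$ residue classes, and let $\delta'_1,\dots,\delta'_s$ be the largest ones. Choose
$h_i\in\ker\Lambda$ monic of degree $\delta_i$. The Wronskian of the $h_i$ has degree
$\sum\delta_i-\binom s2$, since its coefficient in this degree is the Vandermonde determinant of
the $\delta_i$, which is non-zero in $\kappa$.

\medskip

No element of $\ker\Lambda$ has a simple zero at $y_j$. So the span of the $h_i$ has a basis whose
orders of vanishing at $y_j$ are at least $0,2,3,\dots,s$. Hence the Wronskian vanishes at each
$y_j$ to order at least $s-1$, and
$$\sum_i\delta_i\geq\binom s2+(s-1)d'.$$
Since the $\delta'_i$ are distinct, $\sum\delta'_i\leq su-\binom s2$. Therefore
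$$\ell(u+1-k-s)\leq\sum_i(\delta'_i-\delta_i)\leq su-s(s-1)-(s-1)d'.$$
This is the required inequality, with $a=\ell-s$ and $b=s-1$.
\end{proof}

\ssec{The dimension count}

\sssec{}

Divide $\mathsf Z$ into constructible pieces by fixing the following data:

\begin{itemize}
\item the set $J_0$ of indices $j$ for which $y_j$ lies in the support of $f$; put $s=|J_0|$;
\item the number $u$ of points of $f$ in $\BA^1-y$ with multiplicity prime to $\ell$;
\item the number $v$ of points of $f$ in $\BA^1-y$ with multiplicity divisible by $\ell$.
\end{itemize}

Note that $s+u+\ell v\leq m$. On one piece, the data $(f,(y_j)_{j\in J_0})$ vary in a family of
dimension at most $s+u+v$.

\medskip

Fix these data, and let $z_1,\dots,z_u$ be the points counted by $u$. By Lemma \ref{l:eq}, the
tuple $(y_j)_{j\notin J_0}$ lies in one of finitely many fibers of the map
$(\gamma(z_1),\dots,\gamma(z_u))$. Let $k$ be the least rank of a matrix as in Lemma \ref{l:rank},
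with $d'=d-s$. The tangent spaces of these fibers have dimension at most $d-s-k$. So our piece
has dimension at most $d+u+v-k$.

\sssec{}

To obtain \eqref{e:dimZ}, it remains to check that
$$m-u-v+k\geq r_\ell(m,d).$$

If $k=d-s$, the left-hand side is at least $d$, because $m-u-v\geq s$.

\medskip

Otherwise, let $a$ and $b$ be as in Lemma \ref{l:rank}. Put $e=m-u$, so that $e\geq s+\ell v$.
Then
$$\ell(e-v)\geq(\ell-1)e\geq ae+bs.$$
Adding the inequality of Lemma \ref{l:rank}, and using $m\geq d$ and $a\geq1$, we obtain
$$\ell(m-u-v+k)\geq am+bd-ab\geq m+(\ell-2)d-\frac{(\ell-1)^2}{4}\geq\ell\,r_\ell(m,d).$$

This proves Proposition \ref{p:chess}, and with it Theorems \ref{t:van} and \ref{t:main}. \qed

\section{The lower bound}\label{s:lower}

In this section we prove Theorem \ref{t:lower}. As in \cite{DR} and \cite{dFDH}, the test vector
is made of Gauss sums. Implied constants may depend on $q$ and $\ell$.

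\ssec{Reductions}

\sssec{}

Lift each element of $(\BZ/\ell)^\times$ to $(\BZ/n)^\times$. Applied to the exponents $b_P$, this
gives an injection $\CP_\ell(m)\to\CP_n(m)$ that does not change the values of characters of
order dividing $\ell$. So $\Delta_n\geq\Delta_\ell$, and we can assume that $n=\ell$.

\medskip

For a monic $g$, let $\chi_g=(\frac{\cdot}{g})_\ell$. Since $\ell$ is odd, the reciprocity law
reads $\chi_g(f)=\chi_f(g)$ for monic $f$ and $g$. The map $g\mapsto\chi_g$ is a bijection
$\CP_\ell(d)\to\CX_\ell(d)$. Hence $\Delta_\ell(m,d)=\Delta_\ell(d,m)$, and we can assume that
$m\geq d$.

\sssec{}

Put $B=M^{1-1/\ell}Q^{2/\ell}$, so that $B_\ell(M,Q)=\max\{M,B\}$. The trivial character shows
that $\Delta_\ell(m,d)\gg M$. If $d<\ell$ or $m>2d-2$, then $B\ll M$. So it suffices to prove
\begin{equation}\label{e:low}
B\ll d^2\bigl(\Delta_\ell(m,d)+Q\bigr)\quad\text{for }\ell\leq d\leq m\leq2d-2.
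\end{equation}

\ssec{The test vector}

\sssec{}

In what follows, $g$ and $g'$ run over the monic primes of degree $d$. Their number $G$ satisfies
$Q/d\ll G\leq Q$.

\medskip

Let $\mathbf e$ be a non-trivial additive character of $\BF_q$, applied to the coefficient of
$t^{-1}$ in the expansion of a rational function at infinity. For a primitive character $\psi$
modulo $P$, put
$$\tau(\psi)=\sum_{a\bmod P}\psi(a)\,\mathbf e(a/P),\qquad
S_k(\psi)=\sum_{f\text{ monic},\ \deg f\leq k}\psi(f).$$
Our test vector is $\beta_g=Q^{-1/2}\,\ol{\tau(\chi_g)}$. Its entries have absolute value $1$.

\sssec{}

Let $g\neq g'$. The character $\psi=\chi_g\ol{\chi_{g'}}$ is primitive modulo $gg'$, and it is
trivial on $\BF_q^\times$. By the Chinese remainder theorem and reciprocity,
$\tau(\psi)=\tau(\chi_g)\ol{\tau(\chi_{g'})}$.

\medskip

Under the pairing $\mathbf e(fF/gg')$ on residues modulo $gg'$, the annihilator of the polynomials
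of degree $\leq k$ consists of the polynomials of degree $\leq2d-2-k$. So Poisson summation gives
\begin{equation}\label{e:Poisson}
\beta_g\ol{\beta_{g'}}\,S_k(\psi)=q^{k+1-d}\,S_{2d-2-k}(\ol\psi),\qquad0\leq k\leq2d-2.
\end{equation}

The sum of the M\"obius function over the monic polynomials of degree $v$ equals $1$ for $v=0$,
equals $-q$ for $v=1$, and vanishes for $v\geq2$. Hence the sum of $\psi(f)$ over the monic
$\ell$-th power free $f$ of degree $\leq m$ is $S_m(\psi)-qS_{m-\ell}(\psi)$.

\sssec{}

Put $h=2d-2-m$ and $R(k)=\sum_{g\neq g'}S_k(\ol{\chi_g}\chi_{g'})$. We apply the dual form of
\eqref{e:LS}, with $f$ running over the monic $\ell$-th power free polynomials of degree
$\leq m$. Dropping the non-negative terms with $g=g'$ and using \eqref{e:Poisson}, we obtain
\begin{equation}\label{e:test}
G\,\Delta_\ell(m,d)\geq\sum_f\Bigl|\sum_g\beta_g\chi_g(f)\Bigr|^2\geq
q^{m+1-d}\bigl(R(h)-q^{1-\ell}R(h+\ell)\bigr).
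\end{equation}

Let $0\leq k\leq2d$. By reciprocity,
$$R(k)=\sum_{F\text{ monic},\ \deg F\leq k}\Bigl(\Bigl|\sum_g\chi_F(g)\Bigr|^2+O(G)\Bigr).$$
If $F$ is an $\ell$-th power, the inner sum equals $G$. Otherwise it is $O(Q^{1/2})$, by Weil's
Riemann hypothesis for $L(s,\chi_F)$. Writing $\Sigma_j=1+q+\dots+q^j$, we get
$$R(k)=\Sigma_{\lfloor k/\ell\rfloor}\,G^2+O(q^kQ).$$

\sssec{}

Since $q\geq4$ and $\ell\geq3$, we have $q^{1-\ell}\Sigma_{j+1}\leq\frac12\Sigma_j$. So the
right-hand side of \eqref{e:test} is at least
$$\tfrac12\,q^{m+1-d+\lfloor h/\ell\rfloor}\,G^2-O(Q^2).$$
We have $q^{m+\lfloor h/\ell\rfloor}\gg B$. Therefore
$$B\ll\frac QG\,\Delta_\ell(m,d)+\frac{Q^3}{G^2},$$
which implies \eqref{e:low}. This proves Theorem \ref{t:lower}. \qed

\begin{thebibliography}{CDFV}

\bibitem[BY]{BY} S.~Baier and M.~P.~Young, {\it Mean values with cubic characters},
J. Number Theory {\bf 130} (2010).

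\bibitem[BLVZ]{BLVZ} A.~Bj\"orner, L.~Lov\'asz, S.~Vre\'cica and R.~\v Zivaljevi\'c,
{\it Chessboard complexes and matching complexes}, J. London Math. Soc. {\bf 49} (1994).

\bibitem[BZ]{BZ} A.~Bj\"orner and G.~Ziegler, {\it Combinatorial stratification of complex
arrangements}, J. Amer. Math. Soc. {\bf 5} (1992).

\bibitem[BGL]{BGL} V.~Blomer, L.~Goldmakher and B.~Louvel, {\it $L$-functions with $n$-th-order
twists}, Int. Math. Res. Not. (2014).

\bibitem[CDFV]{CDFV} D.~Cohen, G.~Denham, M.~Falk and A.~Varchenko, {\it Critical points and
resonance of hyperplane arrangements}, Canad. J. Math. {\bf 63} (2011).

\bibitem[DFL]{DFL} C.~David, A.~Florea and M.~Lal\'in, {\it Nonvanishing of $L$-functions
associated to fixed order characters over function fields}, arXiv:2506.07815.

\bibitem[dF]{dF} A.~de Faveri, {\it Optimal large sieve for fixed order characters},
arXiv:2610.04045.

\bibitem[dFDH]{dFDH} A.~de Faveri, A.~Dunn and J.~Hoffstein, {\it Non-orthogonality of the cubic
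and quartic large sieves via Rankin--Selberg}, arXiv:2607.07911.

\bibitem[De]{De} P.~Deligne, {\it La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980).

\bibitem[Du]{Du} C.~Dunkl, {\it Differential-difference operators associated to reflection
groups}, Trans. Amer. Math. Soc. {\bf 311} (1989).

\bibitem[DR]{DR} A.~Dunn and M.~Radziwi\l\l, {\it Bias in cubic Gauss sums: Patterson's
conjecture}, Ann. of Math. {\bf 200} (2024).

\bibitem[ES]{ES} J.~Ellenberg and M.~Shusterman, {\it Averages of arithmetic functions over
conductors of function fields}, arXiv:2601.01242.

\bibitem[ETW]{ETW} J.~Ellenberg, T.~Tran and C.~Westerland, {\it Fox--Neuwirth--Fuks cells,
quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[El]{El} P.~D.~T.~A.~Elliott, {\it On the mean value of $f(p)$},
Proc. London Math. Soc. {\bf 21} (1970).

\bibitem[GZ]{GZ} P.~Gao and L.~Zhao, {\it Large sieve inequalities for quartic characters},
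arXiv:1101.3646.

\bibitem[HB1]{HB1} D.~R.~Heath-Brown, {\it A mean value estimate for real character sums},
Acta Arith. {\bf 72} (1995).

\bibitem[HB2]{HB2} D.~R.~Heath-Brown, {\it Kummer's conjecture for cubic Gauss sums},
Israel J. Math. {\bf 120} (2000).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, {\it Sheaves on manifolds}, Springer, 1990.

\bibitem[Ka]{Ka} N.~Katz, {\it Sommes exponentielles}, Ast\'erisque {\bf 79} (1980).

\bibitem[Kn]{Kn} F.~Knudsen, {\it The projectivity of the moduli space of stable curves II},
Math. Scand. {\bf 52} (1983).

\bibitem[Ma]{Ma} Z.~Y.~Ma, {\it Optimal homological vanishing: cancellation of character sums and
Patterson's conjecture over $\BF_q[t]$}, arXiv:2606.26440.

\bibitem[PS]{PS} S.~Papadima and A.~Suciu, {\it The spectral sequence of an equivariant chain
complex and homology with local coefficients}, Trans. Amer. Math. Soc. {\bf 362} (2010).

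\bibitem[SS]{SS} W.~Sawin and M.~Shusterman, {\it M\"obius cancellation on polynomial sequences
and the quadratic Bateman--Horn conjecture over function fields}, arXiv:2008.09905.

\bibitem[SW]{SW} J.~Shareshian and M.~Wachs, {\it Torsion in the matching complex and chessboard
complex}, Adv. Math. {\bf 212} (2007).

\end{thebibliography}

\end{document}
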